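\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath}
\usepackage{hyperref}

\newcommand{\CC}{\mathbf C}
\newcommand{\PP}{\mathbf P}
\newcommand{\QQ}{\mathbf Q}
\newcommand{\RR}{\mathbf R}
\newcommand{\ZZ}{\mathbf Z}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cO}{\mathcal O}
\newcommand{\cV}{\mathcal V}
\newcommand{\fra}{\mathfrak a}
\newcommand{\frb}{\mathfrak b}
\newcommand{\frm}{\mathfrak m}
\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dv}{div}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{corC}{Corollary C}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
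\newtheorem{example}[lemma]{Example}
\numberwithin{equation}{section}

\begin{document}

\title[Valuations and the borderline case of Fujita's conjecture]
{Valuations and separation of points in the borderline case of Fujita's conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Fujita conjectured that if $L$ is ample on a smooth complex projective $n$-fold $X$, then $K_X+(n+1)L$ is very ample unless $L^n=1$. We prove the part of this statement that concerns distinct points, and we show that two points that are not separated lie on a curve of degree one. The first assertion comes from a numerical criterion that extends Reider's criterion for point separation to all dimensions. Tangent vectors are not treated.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

Given an ample line bundle $L$ on a smooth complex projective variety $X$ of dimension $n$, one expects the adjoint bundles $K_X+mL$ to behave at least as well as they do on projective space. Fujita's conjecture~\cite{F1} makes this precise. In the form stated in~\cite[Conjecture~A]{F2}, it predicts that $K_X+mL$ is very ample for $m\geq n+2$, and that
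\begin{equation*}
K_X+(n+1)L\ \text{ is very ample unless }\ L^n=1.
\end{equation*}
This paper is about the second, borderline, assertion. We say that a line bundle $N$ \emph{separates} two distinct points $x,x'$ if the map $H^0(X,N)\to N|_x\oplus N|_{x'}$ is surjective. Our main result proves the assertion for pairs of distinct points, and locates the exceptions.

\begin{thmA}
Let $L$ be ample, and let $x\neq x'$ be points of $X$. If $K_X+(n+1)L$ does not separate $x$ and $x'$, then $L^n=1$, and there is an irreducible curve $C$ through $x$ and $x'$, smooth at both points, such that $L\cdot C=1$.
\end{thmA}

In particular, $|K_X+(n+1)L|$ defines an injective morphism whenever $L^n\geq2$. For example, if $K_X$ is ample and $K_X^n\ge2$, then $|(n+2)K_X|$ is injective.

For surfaces, Theorem~A follows from Reider's theorem~\cite{Rei}. That theorem also shows that $K_X+L$ separates points if $L$ is nef, $L^2>9$, and $L\cdot C\geq 3$ for all curves $C$. Part~(i) of our second result is the same criterion in every dimension. Part~(ii) lowers the required degrees when the volume is large.

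\begin{thmB}
Let $n\geq2$, let $L$ be a nef line bundle, and let $x\neq x'$. Suppose that $L^d\cdot Z\geq\kappa^d$ for every subvariety $Z\subseteq X$ of dimension $d>0$ that contains $x$ or $x'$. Then $K_X+L$ separates $x$ and $x'$ in each of the following cases:
\begin{enumerate}
\item[(i)] $\kappa=n+1$ and $L^n>(n+1)^n$;
\item[(ii)] $L^n=e^un^n$ with $u\geq1$, and $\kappa>n+\frac{n}{n-1}\,ue^{1-u}$.
\end{enumerate}
\end{thmB}

The strict inequality in~(i) is necessary, and the limiting value $n$ in~(ii) is optimal; see \S\ref{S6}. Part~(ii) allows us to go one step below Fujita's bound, under a volume condition that does not depend on the dimension.

\begin{corC}
Let $n\geq2$, and let $L$ be ample with $L^n\geq9$. If $K_X+nL$ does not separate two distinct points, then one of them lies on a subvariety $Z$ of dimension $d>0$ with $L^d\cdot Z=1$.
\end{corC}

We stress that these results fall short of very ampleness. Our argument compares two different points, and it says nothing about tangent vectors.

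In dimension three, point separation was studied by Fujita~\cite{F2}, with a bound larger than the conjectured one. In arbitrary dimension, Angehrn and Siu~\cite{AS} obtained quadratic bounds for freeness and for point separation. The method of cutting down log canonical centers was refined by Helmke~\cite{Hel}, Heier~\cite{Hei} and others. Recently Han~\cite{Han} reached a linear bound for freeness, with leading constant about $1.78$, and also treated point separation. Fujita's freeness conjecture itself is proved in the preprint~\cite{OAI}.

Let us outline the proofs. For a valuation $v$ whose center contains $x$, and a basis $(s_i)$ of $H^0(X,kL)$, consider the quantity
\begin{equation*}
e^{A(v)}\sum_i e^{-v(s_i)/k},
\end{equation*}
where $A(v)$ is the log discrepancy. A valuation that minimizes it determines weights on the basis, and the weighted average of the divisors $\frac1k\dv(s_i)$ is log canonical at $x$. We show that the minimizer is centered at $x$ once the degrees of subvarieties exceed a threshold between $n$ and $n+1$. This threshold is strictly smaller than $n+1$ when $L^n>(n+1)^n$. Given two points, we work at the one where the minimum is larger. Jensen's inequality then forces a suitable weighted divisor to be singular enough at the other point. In the remaining case of Theorem~A, we use a valuation computing an asymptotic log canonical threshold to rule out centers of dimension at least two.

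The quantity above is a finite-level version of the $H$-invariant studied in~\cite{HL,BLXZ}, and the divisors are weighted versions of the basis type divisors of~\cite{FO,BJ}. To our recollection, the strategy of minimizing such a functional and excluding centers of positive dimension is that of~\cite{OAI}. We claim no originality for it, but we prove everything that we need. Bases adapted to two filtrations are a key tool in~\cite{AZ}, and Lemma~\ref{add} is a variant of an argument in~\cite{XZ}.

After some preliminaries in \S\ref{S1}, we introduce the asymptotic invariants in \S\ref{S2} and study the minimizers in \S\ref{S3}. Theorem~B and Corollary~C are proved in \S\ref{S4}, and Theorem~A in \S\ref{S5}. We end with examples in \S\ref{S6}.

\section{Preliminaries}\label{S1}

Throughout, $X$ is a smooth complex projective variety of dimension $n$. Points are closed and subvarieties are irreducible. We abbreviate log canonical to lc.

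\subsection{Valuations}
We use the log discrepancy $A(v)$ of a real valuation $v$ of $\CC(X)$, as defined in~\cite[\S5]{JM}. For $x\in X$, let $\cV_x$ be the set of valuations with $A(v)<\infty$ whose center, viewed as a subvariety, contains $x$. It includes the trivial valuation. Izumi's inequality~\cite[Proposition~5.10]{JM} and the semicontinuity of multiplicity give
\begin{equation}\label{izumi}
v(f)\leq A(v)\ord_x(f)\quad\text{for }v\in\cV_x,\ f\in\cO_{X,x}.
\end{equation}

Given a log resolution of finitely many divisors and ideals, every $v\in\cV_x$ has a \emph{retraction}. This is a valuation in $\cV_x$ that is monomial on the resolution, takes the same values as $v$ on the given divisors and ideals, and has log discrepancy at most $A(v)$; see~\cite[Corollaries~4.8 and~5.4]{JM}. This implies the following for an effective $\RR$-divisor $D$.
\begin{itemize}
\item The pair $(X,D)$ is lc at $x$ if and only if $v(D)\leq A(v)$ for all $v\in\cV_x$.
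\item It is not klt at $x$ if $v(D)\geq A(v)$ for some nontrivial $v\in\cV_x$.
\item If it is lc at $x$, and $v(D)\geq A(v)$ for some $v\in\cV_x$ with center $\{x\}$, then $\{x\}$ is an lc center.
\end{itemize}
For the last assertion, include $\frm_x$ among the ideals being resolved.

\subsection{Adding valuations}

\begin{lemma}\label{add}
Let $v,v'\in\cV_x$, and let $f_1,\dots,f_r\in\cO_{X,x}$ be nonzero. There is $w\in\cV_x$ such that $A(w)\leq A(v)+A(v')$ and $w(f_i)\geq v(f_i)+v'(f_i)$ for all $i$.
\end{lemma}

\begin{proof}
We may assume that $v,v'$ are nontrivial, that $r\geq1$, and that $v(f_i)+v'(f_i)>0$ for all $i$. Choose rational numbers $0<\gamma_i\leq v(f_i)+v'(f_i)$, and $q>0$ such that all $e_i=q/\gamma_i$ are integers. Put $\fra=(f_1^{e_1},\dots,f_r^{e_r})$ and $c=(A(v)+A(v'))/q$. The summation formula for multiplier ideals~\cite{Tak,JoM} says that
\begin{equation*}
\cJ(\fra^c)=\sum_{c_1+\dots+c_r=c}\cJ\Big(\sum_ic_ie_i\dv(f_i)\Big),
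\end{equation*}
where the $c_i$ are nonnegative. Each divisor $D$ on the right satisfies
$v(D)+v'(D)\geq qc=A(v)+A(v')$, hence is not klt at $x$. Therefore $\lct_x(\fra)\leq c$.

Let $w$ be a divisorial valuation computing $\lct_x(\fra)$, scaled so that $w(\fra)=q$. Then $w(f_i)\geq\gamma_i$ and $A(w)\leq A(v)+A(v')$. After retraction to a fixed log resolution of the $f_i$, these valuations lie in a finite union of compact simplices. We conclude by letting $\gamma_i\to v(f_i)+v'(f_i)$.
\end{proof}

\subsection{Lifting sections}
Fix two distinct points $x,x'$.

\begin{definition}
An effective $\RR$-divisor $D$ \emph{isolates} a point $y$ if $(X,D)$ is lc at $y$ and $\{y\}$ is an lc center. It is \emph{separating} if it isolates one of $x,x'$, and either isolates the other or is not lc there.
\end{definition}

\begin{lemma}\label{lift}
Let $N$ be a Cartier divisor such that $N-K_X-D$ is ample. If $D$ isolates $y$, then $y$ is not a base point of $|N|$. If $D$ is separating and neither $x$ nor $x'$ is a base point of $|N|$, then $N$ separates $x$ and $x'$.
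\end{lemma}

\begin{proof}
We use~\cite[Theorem~11.1]{Fno}: if $W$ is a reduced union of lc centers that is disjoint from the non-lc subscheme $W'$ of $(X,D)$, then
$H^0(X,N)\to H^0(W,N)\oplus H^0(W',N)$ is surjective. Taking $W=\{y\}$ gives the first assertion. If $D$ is separating, let $W$ consist of those of $x,x'$ that $D$ isolates. We get a section vanishing at exactly one of the two points, and the second assertion follows.
\end{proof}

\begin{lemma}\label{mobile}
Let $(X,D)$ be lc at $y$, and let $jG$ be a general member of a linear system with finite base locus, where $j$ is a positive integer. If $\tau=\lct_y(X,D;G)<j$, then $D+\tau G$ isolates $y$.
\end{lemma}

\begin{proof}
By Bertini's theorem on a log resolution, $(X,D+jG)$ is lc in a punctured neighborhood of $y$. Hence a divisor computing $\tau$ has center $\{y\}$.
\end{proof}

\section{Asymptotic invariants}\label{S2}

Fix an ample $\QQ$-divisor $P$, and an integer $p\geq1$ such that $B=pP$ is integral and very ample. Put $V_j=H^0(X,jB)$ and $h_j=\dim V_j$.

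\subsection{Filtrations}
A valuation $v\in\cV_x$ filters $V_j$ by the subspaces $\{s\mid v(s)\geq\lambda\}$. A basis is \emph{adapted} to $v$ if each of them is spanned by part of the basis. By the Bruhat decomposition, any two valuations have a common adapted basis. Put
\begin{equation*}
F_{v,j}(t)=\frac{1}{h_j}\dim\{s\in V_j\mid v(s)\geq pjt\},
\end{equation*}
and let $T(v)$ be the supremum of $v(s)/pj$ over all $j\geq1$ and all nonzero $s\in V_j$. By~\eqref{izumi} we have $T(v)\leq A(v)T(\ord_x)<\infty$.

\begin{lemma}\label{okounkov}
For $t\neq T(v)$, the limit $F_v(t)=\lim_jF_{v,j}(t)$ exists, and $F_v^{1/n}$ is concave on $[0,T(v))$. There is a sequence $\epsilon_j\to0$, independent of $v$ and $t$, such that $F_{v,j}(t)\leq F_v(t)+\epsilon_j$.
\end{lemma}

\begin{proof}
This is the standard argument of~\cite[\S2]{BJ}. For $t>T(v)$ all terms vanish. For $t<T(v)$, the subspaces above form a graded linear series containing an ample series~\cite{BC}. Its Okounkov body $\Delta^t$ is contained in the body $\Delta$ of $B$, and $F_v(t)=\vol(\Delta^t)/\vol(\Delta)$ by~\cite{LM}. Concavity follows from the Brunn--Minkowski inequality. Finally,
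\begin{equation*}
h_jF_{v,j}(t)\leq\#(j\Delta^t\cap\ZZ^n)\leq\vol(j\Delta^t+[0,1]^n)\leq j^n\vol(\Delta^t)+O(j^{n-1}).
\end{equation*}
By monotonicity of mixed volumes, the implied constant depends only on $\Delta$.
\end{proof}

For $a>0$ we define
\begin{equation*}
S(v)=\int_0^\infty F_v(t)\,dt\quad\text{and}\quad
\phi_v(a)=1-a\int_0^\infty e^{-at}F_v(t)\,dt.
\end{equation*}
These are the averages of $t$ and of $e^{-at}$ for the probability measure with tail function $F_v$.

\begin{lemma}\label{laplace}
For $0<a\leq1$ we have
\begin{equation*}
\phi_v(a)\geq\frac{\phi_v(1)}{a+(1-a)\phi_v(1)}.
\end{equation*}
\end{lemma}

\begin{proof}
We may assume that $v$ is nontrivial. Define $c>0$ by $\phi_v(1)=c/(c+1)$, and let $g(t)=F_v(t)-e^{-ct}$. Then $\int_0^\infty e^{-t}g(t)\,dt=0$. Since $\log F_v$ is concave and vanishes at $0$, there is $t_0$ such that $g\geq0$ before $t_0$ and $g\leq0$ after $t_0$. Hence
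\begin{equation*}
\int_0^\infty e^{-at}g(t)\,dt=\int_0^\infty\big(e^{(1-a)t}-e^{(1-a)t_0}\big)e^{-t}g(t)\,dt\leq0.
\end{equation*}
This says that $\phi_v(a)\geq c/(c+a)$, as required.
\end{proof}

\subsection{The threshold}
Our basic invariant is
\begin{equation*}
\psi_x(P)=\inf_{v\in\cV_x}e^{A(v)}\phi_v(1)\leq1.
\end{equation*}
For $0<\psi\leq1$ we also put
\begin{equation*}
\kappa_n(\psi)=\Big(\int_0^1\frac{a^n\,da}{a+(1-a)\psi}\Big)^{-1}.
\end{equation*}
This function is continuous and strictly increasing, and $\kappa_n(1)=n+1$. For $n\geq2$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{kappa}
\kappa_n(\psi)\leq n^2\int_0^1a^{n-2}\big(a+(1-a)\psi\big)\,da=n+\frac{n}{n-1}\,\psi.
\end{equation}

\begin{lemma}\label{test}
If $P^n\geq\beta^n$ with $\beta>0$, then
\begin{equation*}
\psi_x(P)\leq\Psi(\beta):=\inf_{s\geq0}\,e^{ns}\int_0^1\exp(-s\beta y^{1/n})\,dy.
\end{equation*}
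The function $\Psi$ is upper semicontinuous. We have $\Psi(\beta)<1$ for $\beta>n+1$, and $\Psi(ne^{u/n})\leq ue^{1-u}$ for $u\geq1$.
\end{lemma}

\begin{proof}
Counting conditions gives $F_{\ord_x}(t)\geq1-(t/\beta)^n$. The first assertion follows by taking $v=s\ord_x$. The function $\Psi$ is an infimum of continuous functions. The derivative at $s=0$ of the expression being minimized is $n-n\beta/(n+1)$, which is negative for $\beta>n+1$.

If $\beta=ne^{u/n}$, then $\beta y^{1/n}\geq n+u+\log y$. The expression is therefore at most $e^{-su}/(1-s)$ for $s<1$, and we take $s=1-1/u$.
\end{proof}

\section{Minimizing valuations}\label{S3}

We keep the notation of \S\ref{S2}. For $0\leq j\leq k$ and $k\geq1$, put
\begin{equation*}
\Theta_{j,k}(v)=\sum_ie^{-v(s_i)/pk},
\end{equation*}
where $(s_i)$ is a basis of $V_j$ adapted to $v$. Any other basis gives a sum at least as large. Lemma~\ref{okounkov} shows that for $j\geq1$,
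\begin{equation}\label{theta}
\frac{\Theta_{j,k}(v)}{h_j}\geq\phi_v(j/k)-\epsilon_j,
\quad\text{and}\quad
\lim_{k\to\infty}\frac{\Theta_{k,k}(v)}{h_k}=\phi_v(1).
\end{equation}
Define
\begin{equation*}
\mu_{x,k}=\inf_{v\in\cV_x}e^{A(v)}\,\frac{\Theta_{k,k}(v)}{h_k}\leq1.
\end{equation*}
A \emph{minimizer} at $x$ of level $k$ is a quasi-monomial valuation achieving this infimum. The goal of this section is the following result.

\begin{theorem}\label{center}
Suppose that $\psi_x(P)\leq\psi$ with $0<\psi\leq1$, and that $\kappa>\kappa_n(\psi)$. If $P^d\cdot Z\geq\kappa^d$ for every subvariety $Z\ni x$ of dimension $d>0$, then for $k\gg0$ every minimizer at $x$ of level $k$ has center $\{x\}$.
\end{theorem}

\subsection{Existence and first variation}

\begin{lemma}
Minimizers exist at every level.
\end{lemma}

\begin{proof}
We minimize $e^{A(v)}\sum_ie^{-v(s_i)/pk}$ over both $v$ and the basis. Fix a basis, and a log resolution $\pi\colon Y\to X$ of $\sum_i\dv(s_i)$, with simple normal crossing divisor $\sum_lE_l$. By retraction, it suffices to consider monomial valuations in the cones given by the sets $I$ with $x\in\pi(\bigcap_{l\in I}E_l)$. On each cone the function is continuous. It is at least $e^{A(v)}$, since some $s_i$ does not vanish at $x$. Hence it attains its minimum.

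This minimum depends only on the numbers $A(\ord_{E_l})$ and $\ord_{E_l}(s_i)$, and on the collection of sets $I$. The bases form an algebraic family. By generic resolution and Noetherian induction, the resolutions can be chosen so that only finitely many such data occur.
\end{proof}

Let $v$ be a minimizer, and let $s=(s_i)$ be any basis of $V_k$ adapted to $v$. Put
\begin{equation}\label{weights}
w_i=\frac{e^{-v(s_i)/pk}}{\Theta_{k,k}(v)}
\quad\text{and}\quad
D_s=\frac1{pk}\sum_iw_i\dv(s_i)\sim_{\RR}P.
\end{equation}

\begin{lemma}\label{variation}
The pair $(X,D_s)$ is lc at $x$, and $v(D_s)=A(v)$.
\end{lemma}

\begin{proof}
Let $v'\in\cV_x$. By Lemma~\ref{add}, applied to $v$ and $tv'$, the function
\begin{equation*}
t\mapsto A(v)+tA(v')+\log\sum_ie^{-(v(s_i)+tv'(s_i))/pk}
\end{equation*}
on $[0,\infty)$ has its minimum at $0$. Its derivative there is $A(v')-v'(D_s)$, which is therefore nonnegative. The equality follows by differentiating along the ray $tv$ at $t=1$.
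\end{proof}

\subsection{Centers of positive dimension}

\begin{proposition}\label{growth}
Suppose that $\kappa>0$ and that $P^d\cdot Z\geq\kappa^d$ for every subvariety $Z\ni x$ of dimension $d>0$. There is an integer $c_0$, independent of $k$, such that every minimizer $v$ of level $k$ with center of positive dimension satisfies
\begin{equation*}
\kappa\sum_{0\leq j<k-c_0}\Theta_{j,k}(v)\leq(k+1)\,\Theta_{k,k}(v).
\end{equation*}
\end{proposition}

\begin{proof}
Let $Z$ be the center of $v$, and let $d=\dim Z$.

\emph{Step 1: moving the point.}
Let $\mathcal F$ be the projective variety of complete flags $V_k=U_1\supset U_2\supset\cdots$ refining the filtration defined by $v$. A basis with $s_i\in U_i\smallsetminus U_{i+1}$ is adapted to $v$, and its weights $w_i$ do not depend on the flag. Let $\frb(U_i)$ be the base ideal of $U_i$. By Lemma~\ref{variation}, the pair $(X,\prod_i\frb(U_i)^{w_i/pk})$ is lc at $x$ for every flag.

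Replace the $w_i$ by strictly smaller positive rational numbers. The pair becomes klt at $x$. By semicontinuity of log canonical thresholds~\cite[\S9.5.D]{Laz}, the non-klt locus is closed in $\mathcal F\times X$. Its image in $X$ is closed and misses $x$, so it does not contain $Z$. There are countably many choices of rational weights. Hence, for a very general $z\in Z$,
\begin{equation}\label{flags}
\Big(X,\prod_i\frb(U_i)^{w_i/pk}\Big)\ \text{is lc at $z$ for every flag in $\mathcal F$}.
\end{equation}

\emph{Step 2: initial exponents.}
The valuation $v$ is monomial on a log smooth model $\pi\colon Y\to X$, with positive weights $\alpha_1,\dots,\alpha_r$ along a stratum $W$ of codimension $r$. If $v$ is trivial, then $r=0$. We have $\pi(W)=Z$. Choose a very general point of $W$, and let $z$ be its image. We may assume that~\eqref{flags} holds, that $Z$ is smooth at $z$, and that $W\to Z$ is smooth at the chosen point.

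Take coordinates $(y,t,u)$ at that point. Here $y_1,\dots,y_r$ define the divisors through $W$, and $t_1,\dots,t_d$ are pulled back from functions on $X$ that give coordinates on $Z$ at $z$. Order the monomials $y^\beta t^\gamma u^\delta$ first by $\langle\alpha,\beta\rangle$, then by $|\gamma|=\sum_l\gamma_l$, and then lexicographically. After trivializing $B$ at $z$, each nonzero section $s$ has a least exponent $\nu(s)=(\beta,\gamma,\delta)$, and $v(s)=\langle\alpha,\beta\rangle$. The map $\nu$ is additive on products and takes exactly $h_j$ values on $V_j\smallsetminus\{0\}$. A basis with distinct exponents is adapted to $v$.

Let $(s_i)$ be such a basis of $V_k$, in increasing order, and write $\nu(s_i)=(\beta_i,\gamma_i,\delta_i)$. Let $v_\epsilon$ be the monomial valuation with weights $\alpha$ on $y$, $\epsilon$ on each $t_l$, and $0$ on $u$. It belongs to $\cV_z$, and $A(v_\epsilon)=A(v)+d\epsilon$. For small $\epsilon>0$ we have $v_\epsilon(s_i)=v(s_i)+\epsilon|\gamma_i|$, and these numbers are nondecreasing in $i$. Apply~\eqref{flags} to the flag defined by this basis. Since $v(D_s)=A(v)$, we obtain
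\begin{equation}\label{upper}
\sum_iw_i|\gamma_i|\leq dpk.
\end{equation}

\emph{Step 3: sections that do not vanish on $Z$.}
The restriction of such a section to $W$ is a nonzero power series in $t$ alone, so its exponent has the form $(0,\gamma,0)$. Let $\Sigma_j\subset\ZZ_{\geq0}^d$ be the set of those $\gamma$ that arise from $V_j$. Its cardinality is the rank of $V_j\to H^0(Z,jB)$. Since $B$ is very ample, $\Sigma_1$ contains $0$ and the unit vectors. Hence $\Sigma_{j+d}\supseteq\Sigma_j+\{0,1\}^d$.

Put $b=\lceil(p\kappa)^d\rceil\leq B^d\cdot Z$. For general $x_0,\dots,x_{d+1}\in V_1$, the restrictions to $Z$ of $1,x_{d+1},\dots,x_{d+1}^{b-1}$ are linearly independent over the polynomial ring $\CC[x_0,\dots,x_d]$. Therefore
\begin{equation}\label{hilbert}
d!\,\#\Sigma_j\geq(p\kappa)^d(j-b)^d\quad\text{for }j\geq b.
\end{equation}
We take $c_0=n+\max_{1\leq d\leq n}\lceil(p\kappa)^d\rceil$.

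\emph{Step 4: the Brunn--Minkowski inequality.}
Fix $(\beta,\delta)$. Let $\Gamma_j$ be the set of $\gamma$ such that $(\beta,\gamma,\delta)$ is the exponent of an element of $V_j$, and put $g_j=(d!\,\#\Gamma_j)^{1/d}$. Suppose that $j<k-c_0$ and $\Gamma_j\neq\emptyset$. With $Q=[0,1]^d$, we have
\begin{equation*}
\Gamma_k+Q\supseteq(\Gamma_j+Q)+(\Sigma_{k-j-d}+Q).
\end{equation*}
The Brunn--Minkowski inequality and~\eqref{hilbert} give $g_k\geq g_j+p\kappa(k-j-c_0)$. Consequently
\begin{equation*}
\sum_{j<k-c_0}\#\Gamma_j\leq\frac1{d!}\int_0^{g_k/p\kappa}(g_k-p\kappa a)^d\,da
=\frac{g_k\,\#\Gamma_k}{(d+1)p\kappa}.
\end{equation*}
Among subsets of $\RR_{\geq0}^d$ of volume $\#\Gamma_k$, the simplex $\{|\xi|\leq g_k\}$ minimizes the integral of $|\xi|$. Hence
\begin{equation*}
\sum_{\gamma\in\Gamma_k}\Big(|\gamma|+\frac d2\Big)=\int_{\Gamma_k+Q}|\xi|\,d\xi
\geq\frac{d}{d+1}\,g_k\,\#\Gamma_k\geq dp\kappa\sum_{j<k-c_0}\#\Gamma_j.
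\end{equation*}
Multiply by $e^{-\langle\alpha,\beta\rangle/pk}$ and sum over $(\beta,\delta)$. By~\eqref{upper}, the left-hand side becomes at most $(dpk+d/2)\Theta_{k,k}(v)$. The right-hand side becomes $dp\kappa\sum_{j<k-c_0}\Theta_{j,k}(v)$. This proves the proposition.
\end{proof}

\subsection{Proof of Theorem~\ref{center}}
Suppose that for infinitely many $k$ there is a minimizer $v_k$ with center of positive dimension. Put $z_k=\Theta_{k,k}(v_k)/h_k=e^{-A(v_k)}\mu_{x,k}$.

We first bound $z_k$ from below. The space $V_k$ separates $k$-jets at $x$. By~\eqref{izumi}, at least $\binom{n+\lfloor k/2\rfloor}{n}$ elements of an adapted basis satisfy $v_k(s)\leq A(v_k)k/2$. Thus $z_k\geq c_1e^{-A(v_k)/2}$ for some $c_1>0$ independent of $k$. Since also $z_k\leq e^{-A(v_k)}$, we get $z_k\geq c_1^2$. After passing to a subsequence, we may assume that $z_k\to z_\infty>0$.

By~\eqref{theta}, we have $\mu_{x,k}\leq\psi_x(P)+o(1)$. This shows that $z_\infty\leq\psi$. Since $\psi_x(P)\leq e^{A(v_k)}\phi_{v_k}(1)$, it also shows that $\liminf_k\phi_{v_k}(1)\geq z_\infty$. We now combine~\eqref{theta}, Lemma~\ref{laplace} and the asymptotic formula $h_j\sim B^nj^n/n!$ to obtain
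\begin{equation*}
\liminf_{k}\frac1k\sum_{j<k-c_0}\frac{\Theta_{j,k}(v_k)}{\Theta_{k,k}(v_k)}
\geq\int_0^1\frac{a^n\,da}{a+(1-a)z_\infty}\geq\frac1{\kappa_n(\psi)}.
\end{equation*}
Proposition~\ref{growth} then gives $\kappa\leq\kappa_n(\psi)$, a contradiction.\qed

\section{Separation of points}\label{S4}

\subsection{Comparing two minimizers}

\begin{proposition}\label{two}
Suppose that the hypotheses of Theorem~\ref{center} hold at $x$. Then some effective $\RR$-divisor $D\sim_\RR P$ isolates $x$. If they also hold at $x'\neq x$, then there is a separating divisor $\RR$-linearly equivalent to $P$.
\end{proposition}

\begin{proof}
The first assertion follows from Theorem~\ref{center} and Lemma~\ref{variation}. For the second, take $k\gg0$ and minimizers $v,v'$ of level $k$, with centers $\{x\}$ and $\{x'\}$. By symmetry, we may assume that $\mu_{x,k}\geq\mu_{x',k}$. Choose a basis $s$ adapted to both valuations, and form $D=D_s$ using the weights~\eqref{weights} of $v$. Then $D$ isolates $x$. By Jensen's inequality,
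\begin{equation*}
\frac{\Theta_{k,k}(v')}{\Theta_{k,k}(v)}=\sum_iw_i\,e^{(v(s_i)-v'(s_i))/pk}\geq e^{v(D)-v'(D)}.
\end{equation*}
Since $v(D)=A(v)$, this gives
\begin{equation*}
v'(D)\geq A(v')+\log\frac{\mu_{x,k}}{\mu_{x',k}}\geq A(v').
\end{equation*}
Hence $D$ either isolates $x'$ or is not lc there.
\end{proof}

\subsection{Proof of Theorem~B}
Put $\beta=(L^n)^{1/n}$. In both cases, Lemma~\ref{test} and~\eqref{kappa} give $\kappa>\kappa_n(\Psi(\beta))$.

The bundle $L$ is nef and big. By Nakamaye's theorem~\cite[Theorem~10.3.5]{Laz}, its augmented base locus is the union of the positive-dimensional subvarieties of degree zero, so it misses $x$ and $x'$. Write $L\sim_\QQ H+G$, where $H$ is ample and $G$ is effective and misses both points. For a small rational $\eta>0$, put
\begin{equation*}
P=(1-\eta)L+\tfrac\eta2H.
\end{equation*}
Then $P$ is ample, and $P^d\cdot Z\geq(1-\eta)^dL^d\cdot Z$ for all $Z$. As $\Psi$ is upper semicontinuous, we may assume that
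$(1-\eta)\kappa>\kappa_n\big(\Psi((1-\eta)\beta)\big)$.
Proposition~\ref{two} therefore applies to $P$ at both points.

If $D\sim_\RR P$, then $L-(D+\eta G)$ is ample. We apply Lemma~\ref{lift} to $D+\eta G$, first for divisors $D$ isolating each of the two points, and then for a separating one.\qed

\subsection{Proof of Corollary~C}
Suppose that neither point lies on a positive-dimensional subvariety of degree one. We apply Theorem~B~(ii) to $nL$, with $\kappa=n+\frac n{n-1}\log2$. Here $u\geq\log9$, so $ue^{1-u}\leq\frac e9\log9<\log2$. The degree conditions hold because $n2^{1/d}\geq\kappa$ for $d<n$, and $n9^{1/n}\geq n+\log9\geq\kappa$.\qed

\section{The borderline case}\label{S5}

We now prove Theorem~A. For curves it follows from Riemann--Roch, so let $n\geq2$. Put $m=n+1$ and $P=mL$, and assume throughout this section that $K_X+P$ does not separate $x$ and $x'$. The invariants of \S\ref{S2} are taken with respect to $P$. We say that $D$ has \emph{degree} $c$ if $D\sim_\RR cL$.

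\subsection{Seshadri constants}

\begin{lemma}\label{seshadri}
There is no separating divisor of degree less than $m$. Moreover, $L^n=1$, and for $y\in\{x,x'\}$ we have
\begin{enumerate}
\item[(a)] $S(v)\leq A(v)$ for all $v\in\cV_y$;
\item[(b)] $F_{\ord_y}(t)=1-(t/m)^n$ on $[0,m)$, and $\epsilon(P;y)=T(\ord_y)=m$.
\end{enumerate}
\end{lemma}

\begin{proof}
First note that~(a) implies both $L^n=1$ and~(b). Indeed, if $P^n=\beta^n$, then $\beta\geq m$, and
\begin{equation*}
n\geq S(\ord_y)\geq\int_0^\beta\big(1-(t/\beta)^n\big)\,dt=\frac{n\beta}{m}.
\end{equation*}
Equality must hold throughout. The value of the Seshadri constant then follows from~\cite[Theorem~2.3]{FK}, which says that $\epsilon(P;y)$ is the largest number up to which $F_{\ord_y}(t)=1-t^n/P^n$.

Suppose instead that~(a) fails at $y$, say $S(v)>A(v)$. Then $e^{tA(v)}\phi_v(t)<1$ for some small $t>0$. By continuity, there is $\psi<1$ such that $\psi_y((1-\eta)P)\leq\psi$ for all small rational $\eta>0$. Since $\kappa_n(\psi)<m$, Theorem~\ref{center} applies to $(1-\eta)P$ at $y$, with $\kappa=(1-\eta)m$.

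In either case, $y$ is not a base point of $|K_X+P|$. In the first case this holds because $\epsilon(P;y)>n$; see~\cite[Proposition~5.1.19]{Laz}. In the second it follows from Proposition~\ref{two} and Lemma~\ref{lift}. Lemma~\ref{lift} now shows that no separating divisor has degree less than $m$. By Proposition~\ref{two}, condition~(a) must hold at one of the points, say $x$.

It remains to rule out $S(v')>A(v')$ for some $v'\in\cV_{x'}$. Given such a $v'$, choose a basis $(s_i)$ of $V_k$ adapted to $\ord_x$ and $v'$, and put $D_k=\frac1{pkh_k}\sum_i\dv(s_i)$. Then $\mult_xD_k\to n$ and $v'(D_k)\to S(v')$. For every $v\in\cV_x$, Lemma~\ref{okounkov} gives
\begin{equation*}
v(D_k)\leq S(v)+\epsilon_kT(v)\leq(1+m\epsilon_k)A(v).
\end{equation*}
Hence, for a small fixed $\theta>0$ and all $k\gg0$, the divisor $(1-\theta)D_k$ is klt at $x$ and not lc at $x'$.

Fix a rational $\eta$ with $0<\eta<1/n$. Since $\epsilon(L;x)=1$, there is a divisor $G$ as in Lemma~\ref{mobile}, with $j>n$, of degree $1+\eta$ and multiplicity one at $x$. Testing with $\ord_x$ shows that
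\begin{equation*}
\tau=\lct_x\big(X,(1-\theta)D_k;G\big)\leq\theta n+o(1).
\end{equation*}
Then $(1-\theta)D_k+\tau G$ is separating. Its degree is at most $m-\theta(1-\eta n)+o(1)$, which is less than $m$ for $k\gg0$. This is a contradiction.
\end{proof}

\subsection{Divisors that are singular at both points}
Since $m^n>2n^n$, counting conditions gives an effective $\QQ$-divisor $G_0\sim_\QQ P$ of multiplicity greater than $n$ at both $x$ and $x'$.

\begin{proposition}\label{curves}
There is an effective $\QQ$-divisor $D$ of degree less than $m$, with multiplicity at least $n$ at $x$ and at $x'$, whose non-klt locus has dimension at most one near these points.
\end{proposition}

\begin{proof}
Let $\fra_k$ be the base ideal of the space of sections in $V_k$ that vanish to order at least $pkn$ at both points. These ideals form a nonzero graded sequence. We claim that the zero locus of $\cJ(\fra_\bullet^{1/p})$ has dimension at most one near $x$ and $x'$.

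The claim implies the proposition. Indeed, for large and divisible $k$, a general such section $s$ gives a divisor $G=\frac1{pk}\dv(s)$ with $\cJ(G)=\cJ(\fra_\bullet^{1/p})$. Replacing $G$ by $(1-\eta)G+\eta G_0$, with $\eta>0$ small and rational, does not enlarge the non-klt locus. Both multiplicities now exceed $n$, so we may scale the divisor down slightly.

Suppose that the claim fails. By symmetry, the zero locus contains a subvariety $Z\ni x$ of dimension at least two. By~\cite[Theorem~7.3]{JM}, a finite log canonical threshold of a graded sequence on a regular excellent $\QQ$-scheme is computed by a valuation. We apply this on $\operatorname{Spec}\cO_{X,Z}$, and compare log discrepancies using~\cite[Proposition~5.13]{JM}. We obtain a nontrivial $v\in\cV_x$, whose center contains $Z$, such that $v(\fra_\bullet)\geq pA(v)$.

\emph{Step 1: an affine lower bound for $v$.}
Consider the vectors $(\mult_xG,\mult_{x'}G,v(G))$, where $G\sim_\QQ P$ is an effective $\QQ$-divisor. This set is closed under rational convex combinations, and it misses the open set
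\begin{equation*}
\{(t,t',r)\mid t>n,\ t'>n,\ r<A(v)\}.
\end{equation*}
Hence a hyperplane separates the two sets. It is not vertical, because of $G_0$. We obtain an affine function $\ell$, nondecreasing in both variables, such that $\ell(n,n)=A(v)$ and
\begin{equation}\label{affine}
v(G)\geq\ell(\mult_xG,\mult_{x'}G)\quad\text{for all such }G.
\end{equation}

\emph{Step 2: determining $\ell$.}
Let $E,E'$ be the exceptional divisors on the blowup of $x$ and $x'$. By Lemma~\ref{seshadri}, the classes $P-mE$ and $P-mE'$ are nef. Hence $P-tE-t'E'$ is ample when $t,t'>0$ and $t+t'<m$. The center of $v$ has positive dimension, so~\eqref{affine} gives $\ell\leq0$ on this triangle. In particular, $\ell(m,0)\leq0$ and $\ell(0,m)\leq0$.

Choose a basis $(s_i)$ of $V_k$ adapted to $\ord_x$ and $\ord_{x'}$. Let $\rho_k$ be the probability measure giving mass $1/h_k$ to each of the points
\begin{equation*}
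\tfrac1{pk}\big(\ord_x(s_i),\ord_{x'}(s_i)\big)\in[0,m]^2,
\end{equation*}
and let $\rho$ be the limit of a subsequence. By Lemma~\ref{seshadri}~(b), both marginals of $\rho$ have support $[0,m]$ and mean $n$.

For $(t,t')$ in the open triangle and $k\gg0$, the space $V_k$ separates simultaneously the jets of order less than $pkt$ at $x$ and less than $pkt'$ at $x'$. The kernels of the two jet maps therefore span $V_k$, and so every $s_i$ lies in one of them. Thus $\rho$ is supported in $\{t+t'\geq m\}$. In view of the marginals, its support contains $(m,0)$ and $(0,m)$.

On the other hand, \eqref{affine} and Lemma~\ref{seshadri}~(a) give
\begin{equation*}
\int\max\{\ell,0\}\,d\rho\leq S(v)\leq A(v)=\ell(n,n)=\int\ell\,d\rho.
\end{equation*}
Hence $\ell\geq0$ on the support of $\rho$. It follows that $\ell(m,0)=\ell(0,m)=0$, that is,
\begin{equation}\label{ell}
\ell(t,t')=\frac{A(v)}{n-1}\,(t+t'-m).
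\end{equation}

\emph{Step 3: a dimension count.}
Fix a large integer $r$, put $\sigma=1/r$, and let $q=pk$ with $k\gg0$. Define
\begin{equation*}
U=\{s\in V_k\mid\ord_x(s)\geq(m-\sigma)q\},\qquad
U'=\{s\in U\mid\ord_{x'}(s)\geq2\sigma q\}.
\end{equation*}
Counting conditions at $x'$ gives
\begin{equation}\label{few}
\dim(U/U')\leq\frac{(2\sigma q)^n}{n!}+o(q^n).
\end{equation}
By~\eqref{affine}, \eqref{ell} and~\eqref{izumi}, every section in $U'$ has multiplicity at least $\sigma q/(n-1)$ along $Z$. Its initial form at $x$ therefore has at least this multiplicity at every point of the projectivized tangent cone of $Z$. This is an infinite subset of $E=\PP^{n-1}$, and we fix $r$ points on it.

Let $(m-\sigma)q\leq j\leq(m-\sigma/2)q$. Since $\epsilon(P;x)=m$, every form of degree $j$ is the initial form of an element of $U$. Since $r\lceil\sigma q/(n-1)\rceil\leq j$, the multiplicity conditions at our $r$ points are independent on these forms. Summing over $j$, we obtain
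\begin{equation*}
\dim(U/U')\geq\frac{\sigma q}2\cdot\frac r{(n-1)!}\Big(\frac{\sigma q}{n-1}\Big)^{n-1}-o(q^n).
\end{equation*}
This contradicts~\eqref{few} when $r$ is large in terms of $n$, and the claim follows.
\end{proof}

\subsection{Proof of Theorem~A}
We have seen that $L^n=1$, so it remains to find the curve. We follow the usual method of cutting down centers~\cite{AS,Hel}.

Let $D$ be as in Proposition~\ref{curves}, of degree $c<m$. Put
\begin{equation*}
\lambda=\max\{\lct_x(D),\lct_{x'}(D)\}\leq1.
\end{equation*}
The pair $(X,\lambda D)$ is not klt at either point, and it is lc at one of them at least. Let $\Sigma$ be the set of $y\in\{x,x'\}$ at which it is lc but $\{y\}$ is not an lc center. Then $\Sigma\neq\emptyset$, since otherwise $\lambda D$ would be separating.

At a point where a pair is lc but not klt, there is a unique minimal lc center, and it is normal at that point~\cite[Theorem~9.1]{Fno}. For $y\in\Sigma$, this center is a curve $C_y$, smooth at $y$. If $\Sigma=\{x,x'\}$, $C_x=C_{x'}$ and $L\cdot C_x=1$, then we are done. Assume that this is not the case.

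The reduced curve $C=\bigcup_{y\in\Sigma}C_y$ is smooth along $\Sigma$, since $y\in C_{y'}$ forces $C_y=C_{y'}$. By our assumption, each $C_y$ contains at most $L\cdot C_y$ points of $\Sigma$. Hence $(1+\eta)L|_C-\sum_{y\in\Sigma}y$ is ample for every rational $\eta>0$.

Let $\frb_j$ be the ideal cosupported on $\Sigma$ that equals $I_C+\frm_y^j$ at each $y\in\Sigma$. By Serre's theorems for $I_C$ and on $C$, the sheaf $\frb_j\otimes\cO_X(j(1+\eta)L)$ is globally generated for large and divisible $j$. Fix such a $j>n$, and let $jG$ be the divisor of a general section. We claim that
\begin{equation}\label{tau}
\tau_y:=\lct_y(X,\lambda D;G)\leq(1-\lambda)n\quad\text{for }y\in\Sigma.
\end{equation}
Let $F$ be an lc place of $(X,\lambda D)$ with center $C_y$. Apply Lemma~\ref{add} to $\ord_y$ and $j\ord_F$, using local equations of the components of $D$ and generators of $I_C$ and $\frm_y$. We obtain $w\in\cV_y$ such that $w(\frb_j)\geq j$ and
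\begin{equation*}
A(w)-w(\lambda D)\leq n-\lambda\mult_yD\leq(1-\lambda)n.
\end{equation*}
Since $w(G)\geq1$, this proves~\eqref{tau}.

Let $\tau=\max_{y\in\Sigma}\tau_y$. The divisor $G$ misses any of $x,x'$ that is not in $\Sigma$, so Lemma~\ref{mobile} shows that $\lambda D+\tau G$ is separating. Its degree is at most $\lambda c+(1-\lambda)(1+\eta)n$, which is less than $m$ when $\eta<1/n$. This contradicts Lemma~\ref{seshadri}.\qed

\section{Examples}\label{S6}

\begin{example}
For $L=\cO(1)$ on $\PP^n$, the bundle $K_X+(n+1)L$ is trivial. Thus the strict inequality in Theorem~B~(i) is needed.

The exceptional case of Theorem~A also occurs in unbounded families. Let $c\geq3$ be odd, and let $X$ be a general hypersurface of degree $2c$ in the weighted projective space $\PP(1^n,2,c)$. Then $X$ is smooth, $L=\cO_X(1)$ is an ample line bundle with $L^n=1$, and $K_X+(n+1)L=\cO_X(c-1)$. The sections of this bundle do not involve the last variable. Hence they do not separate the two points in a general fiber of the double cover $X\to\PP(1^n,2)$.
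\end{example}

\begin{example}
Let $X=\PP^{n-1}\times\PP^1$ and $L=\cO(n,b)$, with $b\geq n$. Every subvariety of dimension $d$ has degree at least $n^d$, and $L^n\to\infty$ as $b\to\infty$. However, $K_X+L$ is trivial on the fibers of the second projection. Therefore no condition on the volume allows $\kappa=n$ in Theorem~B.
\end{example}

\end{document}
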